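\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\E{\mathbb E}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cH{\mathcal H}\def\cL{\mathcal L}
\def\be{\bar\eta}\def\ft{\mathfrak t}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\op}[1]{|\!|\!|#1|\!|\!|}

\title{Universal Current Cumulants of Gradient Lattice Gases on a Ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2008, Appert-Rolland, Derrida, Lecomte and van Wijland predicted that all higher cumulants of the current of a diffusive system on a ring are given by one universal function. We prove this for every gradient exclusion process with speed change that is reversible for the Bernoulli measures, with or without a weak field. No integrability is used. For the weakly asymmetric simple exclusion process, we prove the formula at every tilt up to the dynamical phase transition. In that whole range we also identify the low-lying spectrum and the density fluctuations of the process conditioned on its current.
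\end{abstract}

\noindent\textbf{Key words:} Current fluctuations, exclusion process, Penrose condition, dynamical phase transition.

\smallskip
\noindent\textbf{Mathematics Subject Classification:} 60K35, 60F10, 82C22, 47A55

\section{Introduction}

This paper computes the current fluctuations of diffusive lattice gases on a ring. Background on hydrodynamic limits and on the macroscopic fluctuation theory can be found in \cite{KL,MFT}.

Consider a gas on $N$ sites, at density $m$, in a weak field $E$. Let $\mu_N(\theta)$ be the scaled cumulant generating function of its current, with time in diffusive units. As long as the flat density profile is optimal, the macroscopic theory gives $\mu_N(\theta)\approx N\sigma\theta(\theta+E)$, where $\sigma$ is the mobility \cite{BDGJL,BD}. This expression is quadratic. Every cumulant beyond the second is therefore a finite size effect, which hydrodynamic large deviations do not see. Appert-Rolland, Derrida, Lecomte and van Wijland \cite{ADLW} predicted that these cumulants depend on the jump rates only through the diffusivity $D$, the mobility $\sigma$ and its second derivative $\sigma''$ at density $m$. In our normalization the prediction reads
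\begin{equation}\label{eq:main}
\lim_{N\to\infty}\big[\mu_N(\theta)-N\sigma_N\,\theta(\theta+E)\big]
=D\,\cF\Big(\frac{\sigma\sigma''\,\theta(\theta+E)}{4D^2}\Big),
\end{equation}
where $\sigma_N$ is the finite volume mobility and
\begin{equation}\label{eq:F}
\cF(u):=-4\sum_{n\ge1}\Big[n\pi\sqrt{n^2\pi^2-2u}-n^2\pi^2+u\Big].
\end{equation}
For $|u|<\pi^2/2$ one has $\cF(u)=\sum_{p\ge2}B_{2p-2}(-2u)^p/(p!\,(p-1)!)$, where the $B_j$ are the Bernoulli numbers.

For general systems, \cite{ADLW} obtains \eqref{eq:main} from a formal Gaussian expansion of fluctuating hydrodynamics. For simple exclusion, the formula is supported by Bethe ansatz computations \cite{ADLW,PM,Simon}, which rely on integrability. The singularity of $\cF$ at $\pi^2/2$ is the dynamical phase transition found by Bodineau and Derrida \cite{BD}. The long range correlations that appear before this transition were predicted in \cite{BDLW}.

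On the rigorous side, Bertini, Gabrielli and Landim \cite{BGL} prove a large deviation principle for the weakly asymmetric simple exclusion process (WASEP), which concerns the term of order $N$. The work closest to ours is that of Dagallier \cite{Dag}. By a relative entropy method, he establishes the correlations and fluctuations of the current-biased WASEP in a restricted range of field and tilt. To our knowledge, \eqref{eq:main} had not been proved for any non-integrable model with $\sigma''\neq0$, and the restriction in \cite{Dag} had not been removed.

Our problem has a parallel in the study of the Kuramoto mean field game by Carmona, Cormier and Soner \cite{CCS}. They perturb the uniform state by the implicit function theorem. They then reduce the invertibility of the linearized forward-backward operator to the non-vanishing of a Penrose function in the Laplace domain. The optimality equations of the macroscopic fluctuation theory are a forward-backward system of the same kind. Set
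\begin{equation}\label{eq:param}
a:=\theta+E/2,\qquad b:=\theta(\theta+E),\qquad v:=2a\sigma',\qquad k_n:=2\pi n .
\end{equation}
The Penrose function of the $n$-th Fourier mode is
\begin{equation}\label{eq:P}
P_n(z):=\frac{2b\sigma\sigma''k_n^2}{(Dk_n^2-z-ivk_n)(Dk_n^2+z+ivk_n)},
\end{equation}
which has the form of the function in \cite{CCS} for a single frequency and no discount. No $1-P_n$ vanishes on the imaginary axis if and only if
\begin{equation}\label{eq:penrose}
2b\,\sigma\sigma''<4\pi^2D^2 .
\end{equation}
Following \cite{CCS}, we call \eqref{eq:penrose} the \emph{Penrose condition}. We work with the particle system itself, uniformly in $N$. An implicit function argument gives analyticity in a fixed disc, and the factorization of $1-P_n$ identifies the limit.

Our first result, Theorem~\ref{th:cumulants}, proves \eqref{eq:main} in a complex neighborhood of the origin for all the gradient models defined below, and hence gives every cumulant. Theorem~\ref{th:range} extends the formula to large real tilts. For the WASEP it covers the entire region \eqref{eq:penrose}. Theorem~\ref{th:spectrum} describes the spectrum and the conditioned process. We do not treat non-gradient models, reversible measures other than Bernoulli, or the critical point itself.

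Several other ideas have antecedents. Our replacement estimates are quadratic form versions of the second order Boltzmann--Gibbs principle of Gon\c calves and Jara \cite{GJ}, proved by transporting mass along bonds as in \cite{JM}. Sector conditions were derived from cycle decompositions in \cite{Var}. The passage to the limit follows the pattern of spectral convergence in varying Hilbert spaces \cite{KS}, and the outcome parallels Bogoliubov theory for bosons \cite{Sei}.

Section~\ref{s:model} states the results. Section~\ref{s:pert} contains the perturbation argument, and Section~\ref{s:penrose} identifies the limit. The WASEP is treated in Section~\ref{s:wasep}. The technical estimates are postponed to Sections~\ref{s:est} and~\ref{s:gauss}, and the Appendix lists the classical facts that we use.

\section{Model and Results}\label{s:model}

Let $\T_N:=\Z/N\Z$, and let $\nu$ be the uniform measure on the configurations $\eta\in\{0,1\}^{\T_N}$ with $Nm_N$ particles, where $m_N\to m\in(0,1)$. We write $\av{\cdot}$ for the expectation under $\nu$, and $\|\cdot\|$ for the norm of the complex space $L^2(\nu)$. The configuration $\eta^{uv}$ is obtained by exchanging $\eta_u$ and $\eta_v$. We set
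\[
\nabla_{uv}f(\eta):=f(\eta^{uv})-f(\eta),\qquad \nabla_x:=\nabla_{x,x+1},\qquad
s_x:=\eta_x-\eta_{x+1},\qquad \be_x:=\eta_x-m_N .
\]
For a local function $\varphi$, let $\varphi_x(\eta):=\varphi(\eta_{x+\cdot})$, and let $\tilde\varphi(\rho)$ be its mean under the Bernoulli measure of density $\rho$.

\begin{definition}
A \emph{gradient rate} is a strictly positive local function $c$, independent of $\eta_0$ and $\eta_1$, such that $c_xs_x=h_x-h_{x+1}$ for some local function $h$.
\end{definition}

We fix such a rate and define
\[
\chi(\rho):=\rho(1-\rho),\qquad D(\rho):=\tilde c(\rho),\qquad \sigma(\rho):=\chi(\rho)D(\rho),\qquad \sigma_N:=\tfrac12\av{c_0s_0^2}.
\]
Without an argument, $\chi,D,\sigma,\sigma',\sigma''$ are evaluated at $m$. Taking the Bernoulli covariance of $c_0s_0=h_0-h_1$ with $\sum_{|y|\le R}y\eta_y$, for $R$ large, gives the usual relation $\tilde h'(\rho)=D(\rho)$.

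The occupations of $x$ and $x+1$ are exchanged at rate $N^2c_x\exp(Es_x/2N)$. The case $c\equiv1$ is the WASEP. Let $NQ_t$ be the number of jumps to the right minus the number of jumps to the left up to time $t$, and set
\[
\mu_N(\theta):=\lim_{t\to\infty}\frac1t\log\E\,e^{\theta Q_t}.
\]
The derivative $\mu_N^{(p)}(0)$ is the $p$-th cumulant of $Q_t$ per unit time, as $t\to\infty$.

\subsection{The tilted generator}

For real $\theta$, the number $\mu_N(\theta)$ is the Perron--Frobenius eigenvalue of
\[
\cL_\theta f(\eta):=N^2\sum_xc_x\big[e^{as_x/N}f(\eta^{x,x+1})-e^{Es_x/2N}f(\eta)\big].
\]
Let $u$ and $u^*$ be positive eigenvectors of $\cL_\theta$ and of its adjoint, with $\av{u^*u}=1$. The \emph{driven process} is the stationary Markov process with generator $u^{-1}(\cL_\theta-\mu_N(\theta))u$ and invariant law $u^*u\,\nu$. It is the limit, as $t\to\infty$, of the dynamics weighted by $e^{\theta Q_t}$ and observed around time $t/2$. We introduce
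\[
L:=N^2\sum_xc_x\nabla_x,\qquad A:=N\sum_xc_xs_x\nabla_x,\qquad W:=\frac12\sum_xc_xs_x^2-N\sigma_N .
\]

\begin{lemma}\label{lem:split}
The operator $L$ is symmetric, $A$ is antisymmetric, and
\[
\cL_\theta=\cosh(a/N)\,T_N+N\sigma_Nb+O(1/N),\qquad T_N:=L+a_NA+b_NW,
\]
where $a_N:=N\tanh(a/N)$ and $b_N:=2N^2\big(1-\cosh(E/2N)/\cosh(a/N)\big)$. The error term is a scalar, and it is uniform for bounded complex $\theta$.
\end{lemma}
\begin{proof}
The gradient condition gives $\sum_xc_xs_x=0$. Since $s_x$ changes sign under the exchange at $x$, this makes $A$ antisymmetric. Writing $e^{as/N}=\cosh(a/N)+s\sinh(a/N)$ for $s=\pm1$, we get the decomposition with the scalar $2N^3\sigma_N(\cosh(a/N)-\cosh(E/2N))$.
\end{proof}

\subsection{Main Results}

\begin{theorem}[Universal cumulants]\label{th:cumulants}
For every gradient rate, $m\in(0,1)$ and $E\in\R$, there is $\theta_0>0$ such that $\mu_N$ extends holomorphically to the disc $|\theta|<\theta_0$ for all large $N$, and \eqref{eq:main} holds locally uniformly in this disc. Hence, for $p\ge3$, the cumulant $\mu_N^{(p)}(0)$ converges to the $p$-th derivative at $0$ of the right side of \eqref{eq:main}. In particular, when $E=0$,
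\[
\lim_{N\to\infty}\mu_N^{(2p)}(0)=\frac{(2p)!\,B_{2p-2}}{p!\,(p-1)!}\;D\,\Big(-\frac{\sigma\sigma''}{2D^2}\Big)^{p},\qquad p\ge2 .
\]
\end{theorem}

\begin{theorem}[Range of validity]\label{th:range}
Formula \eqref{eq:main} holds for real $\theta$ in each of the following cases:
\begin{itemize}
\item[(i)] $|\theta|<\theta_0$;
\item[(ii)] $\sigma(\cdot)$ is concave on $[0,1]$ and $\theta(\theta+E)\ge0$;
\item[(iii)] $c\equiv1$ and \eqref{eq:penrose} holds, that is, $m(1-m)\,\theta(\theta+E)>-\pi^2$.
\end{itemize}
\end{theorem}

Case (iii) is sharp up to its boundary, since beyond it the right side of \eqref{eq:main} is not real. For the last result, set
\[
e_n(x):=e^{-ik_nx/N},\qquad Y_n:=N^{-1/2}\sum_xe_n(x)\be_x,\qquad
\omega_n:=\sqrt{D^2k_n^4-2b\sigma\sigma''k_n^2}.
\]

\begin{theorem}[Spectrum and driven process]\label{th:spectrum}
In each case of Theorem~\ref{th:range}, the following hold as $N\to\infty$.
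\begin{itemize}
\item[(a)] The eigenvalues of $\cL_\theta-\mu_N(\theta)$ converge on bounded sets, with algebraic multiplicities, to the numbers
$-\sum_{n\ne0}p_n(\omega_n+ivk_n)$,
where $(p_n)_{n\neq0}$ runs over the finitely supported families of non-negative integers. The spectral gap converges to $\omega_1$.
\item[(b)] Under the driven process, the finite dimensional distributions of $(Y_n(t))_{n\ge1}$ converge to those of independent stationary complex Ornstein--Uhlenbeck processes with
\[
\E\big[y_n(t)\overline{y_n(0)}\big]=\frac{\sigma k_n^2}{\omega_n}\,e^{-(\omega_n+ivk_n)t},\qquad t\ge0 .
\]
\end{itemize}
\end{theorem}

\begin{example}
For $\alpha>-1/2$, the rate $c=1+\alpha(\eta_{-1}+\eta_2)$ is gradient, with $D(\rho)=1+2\alpha\rho$ and $\sigma''(\rho)=4\alpha-2-12\alpha\rho$. For $E=0$, the fourth cumulant converges to $(\sigma\sigma'')^2/2D^3$. If moreover $-1/4\le\alpha\le1/2$, then $\sigma(\cdot)$ is concave and \eqref{eq:main} holds for every real $\theta$.
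\end{example}

\section{Perturbation of the uniform measure}\label{s:pert}

\subsection{Reformulation}

Set
\[
\cE(f):=-\av{\bar fLf}=\frac{N^2}2\sum_x\av{c_x|\nabla_xf|^2},\qquad \|f\|_1^2:=\|f\|^2+\cE(f).
\]
For a function $V$ and an operator $B$, let
\[
\|V\|_{-1}:=\sup_f\frac{|\av{\bar fV}|}{\|f\|_1},\qquad
\op{B}:=\sup_{f,g}\frac{|\av{\bar fBg}|}{\|f\|_1\|g\|_1}.
\]
Inside $\op{\cdot}$, functions act by multiplication. Constants $C$ never depend on $N$, and $N$ is always taken large in terms of the other parameters. For an integer $M\ge8$ we write
\[
\ell:=\lfloor N/M\rfloor,\qquad \rho^\ell_x:=\frac1\ell\sum_{j=1}^\ell\eta_{x+j},\qquad q_n:=\frac1\ell\sum_{j=1}^\ell e^{ik_nj/N}.
\]
Fourier sums on $\T_N$ run over $-N/2<n\le N/2$. We have $|q_n|\le\min(1,M/|n|)$, and $q_n\to1$ when $N\to\infty$ and then $M\to\infty$.

The following bounds are proved in Section~\ref{s:est}.

\begin{lemma}\label{lem:bounds}
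There is a constant $C$, independent of $M$, such that:
\begin{itemize}
\item[(a)] $|\av{\bar fAg}|\le C\,\cE(f)^{1/2}\cE(g)^{1/2}$;
\item[(b)] $\op W\le C$;
\item[(c)] $W=\sum_x[\sigma(\rho_x^\ell)-\sigma(m_N)]+W'+W''$, with $|W'|\le CM$ and $\op{W''}\le CM^{-1/2}$.
\end{itemize}
\end{lemma}

\begin{definition}
The model is \emph{coercive at} $b\in\R$ if there are $\delta,C>0$ such that, for all large $N$ and all $f$,
\[
b\av{W|f|^2}\le(1-\delta)\cE(f)+C\|f\|^2 .
\]
\end{definition}

The next proposition is proved in Section~\ref{s:penrose}.

\begin{proposition}\label{pro:sufficient}
Let $\theta$ be real. If \eqref{eq:penrose} holds and the model is coercive at $b$, then \eqref{eq:main} and the conclusions of Theorem~\ref{th:spectrum} hold.
\end{proposition}

For real $\theta$, let $\lambda_N(\theta)$ be the Perron--Frobenius eigenvalue of $T_N$.

\begin{proposition}\label{pro:analytic}
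There is $\theta_0>0$ such that, for all large $N$, the function $\lambda_N$ extends holomorphically to $|\theta|<\theta_0$, with a bound independent of $N$.
\end{proposition}
\begin{proof}
For complex $|\theta|\le1$ we have $|\operatorname{Im}a_N|+|b_N|\le C|\theta|$. The operator $B_\theta:=-(L+a_NA)$ annihilates constants and preserves the functions of mean zero. Since $\av{\bar fAf}$ is imaginary, Lemma~\ref{lem:bounds}(a) and the Poincar\'e inequality \eqref{eq:poincare} give, for $\theta$ small and $\av f=0$,
\[
\operatorname{Re}\av{\bar fB_\theta f}\ge(1-C|\theta|)\,\cE(f)\ge C^{-1}\|f\|_1^2 .
\]
Thus $B_\theta$ is invertible on functions of mean zero, and $\|B_\theta^{-1}V\|_1\le C\|V\|_{-1}$. Consider
\[
\Gamma_\theta(f):=b_N\,B_\theta^{-1}\big[(W-\av{Wf})(1+f)\big],\qquad \av f=0,\quad \|f\|_1\le1 .
\]
The bracket has mean zero because $\av W=0$. By Lemma~\ref{lem:bounds}(b), the map $\Gamma_\theta$ is bounded by $C|\theta|$ and is $C|\theta|$-Lipschitz for $\|\cdot\|_1$. So it is a contraction of the ball for $|\theta|<\theta_0$, with $\theta_0$ independent of $N$. Its fixed point $f_\theta$ is a uniform limit of holomorphic iterates, and
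\[
T_N(1+f_\theta)=b_N\av{Wf_\theta}\,(1+f_\theta).
\]
The eigenvalue $b_N\av{Wf_\theta}$ is holomorphic and bounded by $C$. It equals $\lambda_N(\theta)$ for real $\theta$ near $0$, because $\lambda_N(0)=0$ is simple. The function $\lambda_N$ is real analytic, so the two agree on $(-\theta_0,\theta_0)$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:cumulants} and of cases (i) and (ii)}

Decrease $\theta_0$ so that, for $|\theta|<\theta_0$, both $|b|\op W\le1/2$ and $|2b\sigma\sigma''|<4\pi^2D^2$. Proposition~\ref{pro:sufficient} then applies on $(-\theta_0,\theta_0)$, which gives case (i) of Theorems~\ref{th:range} and~\ref{th:spectrum}. By Lemma~\ref{lem:split} and Proposition~\ref{pro:analytic}, the functions $\mu_N-N\sigma_Nb$ are holomorphic and uniformly bounded in the disc. Vitali's theorem gives Theorem~\ref{th:cumulants}.

In case (ii), we have $b\sigma''\le0$, so \eqref{eq:penrose} holds. Jensen's inequality gives $\sum_x\sigma(\rho_x^\ell)\le N\sigma(m_N)$. By Lemma~\ref{lem:bounds}(c),
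\[
\av{W|f|^2}\le CM\|f\|^2+CM^{-1/2}\|f\|_1^2 .
\]
Taking $M$ large shows that the model is coercive at every $b\ge0$, and Proposition~\ref{pro:sufficient} applies.\qed

\section{Penrose Characterization}\label{s:penrose}

In this section $\theta$ is real and \eqref{eq:penrose} holds.

\subsection{The limiting operator}

Let $\gamma$ be the law of independent circular complex Gaussian variables $(y_n)_{n\ge1}$ with $\E|y_n|^2=\chi$. Put $y_{-n}:=\bar y_n$ and $\partial_n:=\partial/\partial y_n$. Let $\cH:=L^2(\gamma)$, with scalar product $(g,f):=\int\bar gf\,d\gamma$. Let $\cH^1$ be the closure of the polynomials in $(y_n)_{n\neq0}$ for the norm
\[
\|f\|_1^2:=\|f\|^2+\cE_\infty(f),\qquad \cE_\infty(f):=\sigma\sum_{n\ne0}k_n^2\|\partial_nf\|^2 .
\]
The limit of $T_N$ will be
\[
T_\infty:=\sum_{n\ne0}\Big[\sigma k_n^2\,\partial_n\partial_{-n}-(Dk_n^2+ivk_n)\,y_n\partial_n+\frac{b\sigma''}2\,(|y_n|^2-\chi)\Big],
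\]
understood through its form on $\cH^1$,
\[
\ft(g,f):=-\chi\sum_{n\ne0}(Dk_n^2+ivk_n)(\partial_ng,\partial_nf)+\frac{b\sigma''}2\sum_{n\ne0}\big(g,(|y_n|^2-\chi)f\big).
\]
Gaussian integration by parts gives $(g,(|y_n|^2-\chi)f)=\chi\int y_n\partial_n(\bar gf)\,d\gamma$ and $\|y_nf\|\le C\|f\|_1$. By Cauchy--Schwarz,
\begin{equation}\label{eq:tail}
\sum_{|n|>R}\big|\big(g,(|y_n|^2-\chi)f\big)\big|\le C(1+R)^{-1/2}\|g\|_1\|f\|_1,\qquad R\ge0 .
\end{equation}
In particular, $\ft$ is continuous on $\cH^1\times\cH^1$. Let $\lambda_\infty$ be the right side of \eqref{eq:main}. For $p=(p_n)$ as in Theorem~\ref{th:spectrum}, set $\Lambda_p:=\lambda_\infty-\sum_{n\ne0}p_n(\omega_n+ivk_n)$.

\begin{lemma}\label{lem:diag}
There is an orthonormal basis $(\Psi_p)$ of $\cH$, contained in $\cH^1$, such that
\[
\ft(\Psi_p,f)=\Lambda_p(\Psi_p,f),\qquad f\in\cH^1 .
\]
The function $\Psi_0$ is positive. If $e^{tT_\infty}$ denotes the semigroup with $e^{tT_\infty}\Psi_p=e^{t\Lambda_p}\Psi_p$, then $\Psi_0^{-1}e^{t(T_\infty-\lambda_\infty)}\Psi_0$ is the Ornstein--Uhlenbeck semigroup of Theorem~\ref{th:spectrum}(b).
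\end{lemma}
\begin{proof}
With $\zeta:=z+ivk_n$, the Penrose function factorizes as
\[
1-P_n(z)=\frac{\omega_n+\zeta}{Dk_n^2+\zeta}\cdot\frac{\omega_n-\zeta}{Dk_n^2-\zeta},
\]
and $\omega_n>0$ by \eqref{eq:penrose}. We select the decaying factor. For $n\ge1$, let $\psi_n$ be proportional to $\exp(\alpha_n|y_n|^2)$, where $\alpha_n:=(Dk_n^2-\omega_n)/(2\sigma k_n^2)$. This number solves
\[
2\sigma k_n^2\alpha_n^2-2Dk_n^2\alpha_n+b\sigma''=0 .
\]
Since $1/\chi-2\alpha_n=\omega_n/(\sigma k_n^2)>0$, we may normalize $\psi_n$ in $\cH$. Under $\psi_n^2\gamma$, the variable $y_n$ is Gaussian with variance $\sigma k_n^2/\omega_n$. Conjugation by $\psi_n$ turns the terms $\pm n$ of $T_\infty$ into
\[
\big(Dk_n^2-\omega_n-b\sigma''\chi\big)+2\sigma k_n^2\,\partial_n\partial_{-n}-(\omega_n+ivk_n)y_n\partial_n-(\omega_n-ivk_n)y_{-n}\partial_{-n}.
\]
Up to the constant, this is the required Ornstein--Uhlenbeck generator. It is normal, and its eigenfunctions are the complex Hermite polynomials. By \eqref{eq:F}, the constants add up to $\lambda_\infty$.

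We have $\alpha_n=O(n^{-2})$, so $\|\psi_n-1\|=O(n^{-2})$ and $\cE_\infty(\psi_n)=O(n^{-2})$. Hence $\prod_{n\le R}\psi_n$ converges in $\cH^1$ to a function $\Psi_0$. By Kakutani's theorem $\Psi_0>0$, and $\Psi_0^2\gamma$ is the product of the Gaussian laws above. Let $\Psi_p$ be $\Psi_0$ times the corresponding product of normalized Hermite polynomials. These functions form an orthonormal basis, and they are the limits in $\cH^1$ of their truncations to $n\le R$. The truncations satisfy the eigenvalue identity with the potential restricted to $|n|\le R$. We let $R\to\infty$ using \eqref{eq:tail}.
\end{proof}

\begin{remark}
The factorization also gives
\[
\lambda_\infty=-\sum_{n\ge1}\int_\R\big[\log(1-P_n(i\tau))+P_n(i\tau)\big]\frac{d\tau}{2\pi}.
\]
So the universal function is a renormalized logarithmic integral of the Penrose function.
\end{remark}

\subsection{Proof of Proposition~\ref{pro:sufficient}}

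For a polynomial $G$, write $G_N:=G(Y)\in L^2(\nu)$. The following lemma is proved in Section~\ref{s:gauss}.

\begin{lemma}\label{lem:limit}
There are linear isometries $J_N:L^2(\nu)\to\cH$ with the following properties, valid along any subsequence.
\begin{itemize}
\item[(a)] $J_NG_N\to G$ for every polynomial $G$. If $J_Nf_N\to f$, and $\phi$ is a bounded continuous function of finitely many $y_n$, then $J_N(\phi(Y)f_N)\to\phi f$.
\item[(b)] If $\|f_N\|_1$ is bounded, then $(J_Nf_N)$ is relatively compact in $\cH$.
\item[(c)] If $\|f_N\|_1$ is bounded and $J_Nf_N\to f$, then $f\in\cH^1$ and $\av{\bar G_NT_Nf_N}\to\ft(G,f)$ for every polynomial $G$.
\end{itemize}
\end{lemma}

\noindent\textbf{Step 1.} We show that the resolvents converge in norm. Since $b_N\to b$ and $\op W\le C$, coercivity provides a real $z>\lambda_\infty$ such that
\begin{equation}\label{eq:coer}
\operatorname{Re}\av{\bar f(z-T_N)f}\ge C^{-1}\|f\|_1^2 .
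\end{equation}
Set $R_N:=J_N(z-T_N)^{-1}J_N^*$, and define $R_\infty$ by $R_\infty\Psi_p:=(z-\Lambda_p)^{-1}\Psi_p$. The operator $R_\infty$ is compact because $\omega_n\to\infty$.

Suppose that $g_N\to g$ weakly in $\cH$, and put $f_N:=(z-T_N)^{-1}J_N^*g_N$. By \eqref{eq:coer}, $\|f_N\|_1$ is bounded. By Lemma~\ref{lem:limit}, every subsequence has a further subsequence along which $J_Nf_N$ converges to some $f\in\cH^1$ with
\[
z(G,f)-\ft(G,f)=(G,g)
\]
for all polynomials $G$. By density this extends to $G=\Psi_p$, so $f=R_\infty g$. Thus $R_Ng_N\to R_\infty g$. By compactness, $R_\infty g_N\to R_\infty g$ as well. Choosing unit vectors $g_N$ that nearly realize the operator norm, we conclude that $\|R_N-R_\infty\|\to0$.

\medskip\noindent\textbf{Step 2.} Norm convergence implies that the non-zero eigenvalues converge with their multiplicities, and that their Riesz projections converge in norm \cite[IV.3]{Kato}. By the Perron--Frobenius theorem, $(z-\lambda_N)^{-1}$ is the eigenvalue of $R_N$ of largest modulus. The corresponding eigenvalue of $R_\infty$ is $(z-\lambda_\infty)^{-1}$. It is simple and strictly dominant. Hence $\lambda_N\to\lambda_\infty$, which is \eqref{eq:main} by Lemma~\ref{lem:split}.

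Since $\cL_\theta-\mu_N=\cosh(a/N)(T_N-\lambda_N)$, we also obtain the first part of Theorem~\ref{th:spectrum}(a). If an eigenvalue of $T_N$ has real part bounded below, then \eqref{eq:coer} bounds $\|f\|_1$ for its normalized eigenvector $f$. Lemma~\ref{lem:bounds}(a) then bounds its imaginary part. So the gap converges to $\min_n\omega_n=\omega_1$.

\medskip\noindent\textbf{Step 3.} By \eqref{eq:coer}, $\|e^{tT_N}\|\le e^{zt}$. Fix $p$ and let $f_N:=(z-\Lambda_p)(z-T_N)^{-1}J_N^*\Psi_p$. Then $J_Nf_N\to\Psi_p$, and
\[
(T_N-\Lambda_p)f_N=(z-\Lambda_p)(f_N-J_N^*\Psi_p)\to0 .
\]
Duhamel's formula and the density of the span of the $\Psi_p$ show that $J_Ne^{tT_N}J_N^*\to e^{tT_\infty}$ strongly, locally uniformly in $t$. By Step 2, the eigenvectors can be rescaled by scalars, keeping $\av{\overline{u^*}u}=1$, so that $J_Nu\to\Psi_0$ and $J_Nu^*\to\Psi_0$. The finite dimensional distributions of the driven process are given by
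\[
\av{\overline{u^*}\,\phi_0(Y)\,e^{t_1(\cL_\theta-\mu_N)}\phi_1(Y)\cdots e^{t_j(\cL_\theta-\mu_N)}\phi_j(Y)\,u}.
\]
By Lemma~\ref{lem:limit}(a), these converge to the same expressions built from $\Psi_0$ and $T_\infty-\lambda_\infty$. Lemma~\ref{lem:diag} then gives Theorem~\ref{th:spectrum}(b).\qed

\section{The case of simple exclusion}\label{s:wasep}

Let $c\equiv1$ and $Z:=\sum_x\be_x\be_{x+1}$. Since $\sum_x\be_x^2=N\chi(m_N)$, we have
\[
\sum_xs_x^2=2N\chi(m_N)-2Z,\qquad W=\av Z-Z,\qquad \av Z=O(1).
\]
The main result of this section is the following.

\begin{proposition}\label{pro:wasep}
For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all large $N$ and all $f$,
\[
\frac{\pi^2}\chi\av{Z|f|^2}\le(1+\varepsilon)\cE(f)+C_\varepsilon\|f\|^2 .
\]
\end{proposition}

\noindent\emph{Proof of case (iii).} If $b\ge0$, we are in case (ii). If $-\pi^2/\chi<b<0$, then $bW=|b|Z+O(1)$, and Proposition~\ref{pro:wasep} gives coercivity at $b$. Proposition~\ref{pro:sufficient} completes the proofs of Theorems~\ref{th:range} and~\ref{th:spectrum}.\qed

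\begin{proof}[Proof of Proposition~\ref{pro:wasep}]
We use the integration by parts inequality \eqref{eq:ibp}, and the bound $\op{|Y_n|^2}\le C$, uniform in $n$, which follows from Lemma~\ref{lem:linear}. Write $V\preceq V'$ if for every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all large $N$ and all $f$,
\[
\av{(V-V')|f|^2}\le\varepsilon\cE(f)+C_\varepsilon\|f\|^2 .
\]
Define the height function by $H_x-H_{x-1}=\be_x$ and $\sum_xH_x=0$. Set $w_x:=H_x^2/N^2$. Then $|H_x|\le N$, $0\le w_x\le1$ and $|w_{x+1}-w_x|\le2/N$.

\medskip\noindent\textbf{Step 1.} We claim that $\sum_xw_x\preceq Z/4\pi^2$. By Parseval's identity,
\[
\sum_xw_x=\sum_{n\ne0}\frac{|Y_n|^2}{4N^2\sin^2(\pi n/N)},\qquad
\sum_x(\rho_x^\ell-m_N)^2=\sum_{n\ne0}|q_n|^2|Y_n|^2 .
\]
The coefficients of the first sum are at most $1/(16n^2)$, so $\op{\sum_xw_x}\le C$. By Lemma~\ref{lem:bounds}(c), the second sum differs from $Z$ by a function bounded by $CM$ and a term of norm $\op{\cdot}$ at most $CM^{-1/2}$. By dominated convergence,
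\[
\sum_{n\ne0}\Big(\frac1{4N^2\sin^2(\pi n/N)}-\frac{|q_n|^2}{4\pi^2}\Big)_+
\]
tends to $0$ when $N\to\infty$ and then $M\to\infty$. The claim follows.

\medskip\noindent\textbf{Step 2.} We claim that $-\sum_xw_x\be_x\be_{x+1}\preceq0$. Fix an integer $r\ge2$. Expanding the square and shifting the indices of $w$,
\[
0\le\sum_xw_x(\be_x+\dots+\be_{x+r-1})^2\le r\sum_xw_x+2\sum_{j=1}^{r-1}(r-j)\sum_xw_x\be_x\be_{x+j}+C_r .
\]
Exchanging the sites $x+1$ and $x+j$ changes $H_x$ by at most $j/N$. By \eqref{eq:ibp} and \eqref{eq:move},
\[
\Big|\sum_x\av{w_x\be_x(\eta_{x+1}-\eta_{x+j})|f|^2}\Big|\le C_rN^{-1/2}\|f\|_1\|f\|+C_r\|f\|^2 .
\]
As $2\sum_j(r-j)=r(r-1)$, we obtain $-\sum_xw_x\be_x\be_{x+1}\preceq(r-1)^{-1}\sum_xw_x$. Since $r$ is arbitrary and $\op{\sum_xw_x}\le C$, the claim follows.

\medskip\noindent\textbf{Step 3.} The exchange at the bond $(x,x+1)$ changes $H_x$ by $-(1-1/N)s_x$. Therefore
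\[
K_x:=H_x-\tfrac12(1-1/N)s_x
\]
is invariant under this exchange. By \eqref{eq:ibp} and Young's inequality, for every $\alpha>0$,
\begin{equation}\label{eq:test}
\alpha\sum_x\av{s_xK_x|f|^2}\le\cE(f)+\frac{\alpha^2}{2N^2}\sum_x\av{s_x^2K_x^2|f|^2}.
\end{equation}
Summation by parts gives $\sum_xs_xH_x=\sum_x\be_x^2$, and hence $\sum_xs_xK_x=Z+O(1)$. On the right side, replacing $K_x$ by $H_x$ costs $O(1)$, and
\[
s_x^2=2\chi(m_N)+(1-2m_N)(\be_x+\be_{x+1})-2\be_x\be_{x+1}.
\]
Both $H_x^2\be_x$ and $H_{x-1}^2\be_x$ equal $(H_x^3-H_{x-1}^3)/3+O(N)$. So the middle term telescopes up to $O(N^2)$. With Steps 1 and 2, we find
\[
\frac1{2N^2}\sum_xs_x^2K_x^2=\chi(m_N)\sum_xw_x-\sum_xw_x\be_x\be_{x+1}+O(1)\preceq\frac{\chi}{4\pi^2}Z .
\]
Finally, take $\alpha=2\pi^2/\chi$ in \eqref{eq:test}, for which $\alpha-\alpha^2\chi/4\pi^2=\pi^2/\chi$.
\end{proof}

\section{Estimates}\label{s:est}

This section proves Lemma~\ref{lem:bounds}. The basic tool is the following inequality, for real $w$:
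\begin{equation}\label{eq:ibp}
\big|\av{(\eta_u-\eta_v)w|f|^2}\big|\le\|\nabla_{uv}f\|\,\|(\eta_u-\eta_v)wf\|+2\|\nabla_{uv}w\|_\infty\|f\|^2 .
\end{equation}
If $w$ is invariant under the exchange, the left side equals $\frac12|\av{(\eta_u-\eta_v)w\nabla_{uv}|f|^2}|$, and Cauchy--Schwarz gives \eqref{eq:ibp}. In general, apply this to the invariant function $w+\frac12\nabla_{uv}w$ and use $\|\nabla_{uv}f\|\le2\|f\|$.

\subsection{Replacement of local functions}

For a finite set $S$ of sites, write $\be_S:=\prod_{u\in S}\be_u$.

\begin{lemma}\label{lem:linear}
Let $S\ne\emptyset$ and $X:=\sum_xt_x\be_{S+x}$, with deterministic $t_x$. Then
\[
\|Xf\|\le C|t|\,\|f\|_1,\qquad |t|^2:=\sum_x|t_x|^2,
\]
where $C$ depends on $S$ only through $|S|$.
\end{lemma}
\begin{proof}
We may assume that $t$ is real and $0\in S$. Let $S':=S\setminus\{0\}$. Since $\be_x=N^{-1}\sum_y(\eta_x-\eta_y)$,
\[
\|Xf\|^2=\frac1N\sum_{x,y}t_x\av{(\eta_x-\eta_y)\,\be_{S'+x}X\,|f|^2}.
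\]
The terms with $y\in S+x$ contribute at most $C|t|\,\|Xf\|\|f\|$. For the other terms, $\be_{S'+x}$ is invariant under the exchange of $x$ and $y$. Also $|\nabla_{xy}X|\le2(t_x^*+t_y^*)$, where $t_x^*:=\sum_{u\in S}|t_{x-u}|$. By \eqref{eq:ibp}, these terms contribute at most
\[
\frac{\|Xf\|}N\sum_{x,y}|t_x|\,\|\nabla_{xy}f\|+\frac{4\|f\|^2}N\sum_{x,y}|t_x|(t^*_x+t^*_y)
\le C|t|\,\|Xf\|\|f\|_1+C|t|^2\|f\|^2 ,
\]
where we used Cauchy--Schwarz and \eqref{eq:move}. Solving this quadratic inequality in $\|Xf\|$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:slide}
Let $S$ and $S'$ be subsets of an interval of length $l\le N/2$, with $|S|=|S'|=d\ge2$. For deterministic weights $|w_x|\le1$,
\[
\op{\textstyle\sum_xw_x(\be_{S+x}-\be_{S'+x})}\le C_d\sqrt{l/N}.
\]
\end{lemma}
\begin{proof}
We may take $w$ real. One can pass from $S$ to $S'$ by at most $2d$ moves, each sliding one point across vacant sites: pack the points to the left, then unpack them. So assume that $S=S_0\cup\{u\}$ and $S'=S_0\cup\{u'\}$, where $u<u'$ and $S_0$ avoids $[u,u']$. Then
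\[
\sum_xw_x(\be_{S+x}-\be_{S'+x})=\sum_ys_yV_y,\qquad V_y:=\sum_{i=u}^{u'-1}w_{y-i}\,\be_{S_0+y-i}.
\]
The function $V_y$ does not involve the sites $y$ and $y+1$. Lemma~\ref{lem:linear} gives $\|V_yf\|\le C\sqrt l\,\|f\|_1$. By \eqref{eq:ibp},
\[
\Big|\sum_y\av{s_yV_y|f|^2}\Big|\le\sum_y\|\nabla_yf\|\,\|V_yf\|\le\frac{C\|f\|_1}N\,\sqrt{Nl}\;\|f\|_1 .
\]
The bound for two different functions follows by polarization.
\end{proof}

\begin{corollary}\label{cor:fourier}
Fix $S\subset\Z$ with $|S|=d\ge2$, and let $|w_x|\le1$ be deterministic. Set
\[
X_n:=N^{-1/2}\sum_xw_xe_n(x)\,\be_{\{2-d,\dots,0\}+x}.
\]
Then $\op{Y_nX_{-n}}\le C$ uniformly in $n$, and
\begin{equation}\label{eq:fourier}
\op{\textstyle\sum_xw_x\be_{S+x}-\sum_{n\ne0}q_n^2\,Y_nX_{-n}}\le CM^{-1/2},
\qquad
\op{\textstyle\sum_xw_x\be_{S+x}}\le C .
\end{equation}
\end{corollary}
\begin{proof}
The first assertion follows from Lemma~\ref{lem:linear}, applied to each factor. Next, average Lemma~\ref{lem:slide} over the sets $S'=\{2-d,\dots,0\}\cup\{j+j'\}$ with $1\le j,j'\le\ell$. Writing the result in Fourier variables gives the first bound in \eqref{eq:fourier}. The second follows by taking $M=8$, since $\sum_n|q_n|^2\le C$ for this value.
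\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bounds}(b) and (c)]
Any local function has a finite expansion $\varphi=\sum_S\hat\varphi(S)\be_S$ with bounded coefficients, and
\begin{equation}\label{eq:expand}
\tilde\varphi(\rho)=\sum_S\hat\varphi(S)\,(\rho-m_N)^{|S|}.
\end{equation}
Take $\varphi=\frac12c_0s_0^2$, so that $\tilde\varphi=\sigma(\cdot)$. The terms of degree one vanish after summation over the ring. By \eqref{eq:fourier},
\[
\op{\textstyle\sum_x\varphi_x-N\sigma(m_N)}\le C .
\]
Testing with constants gives $N\sigma_N=N\sigma(m_N)+O(1)$, and (b) follows.

For (c), use Lemma~\ref{lem:slide} to replace each $S$ with $|S|\ge2$ by a uniformly chosen subset $S'\subset\{1,\dots,\ell\}$ of the same size. This costs $CM^{-1/2}$ in $\op{\cdot}$. Comparing sampling with and without replacement, the average of $\be_{S'+x}$ is $(\rho_x^\ell-m_N)^{|S|}+O(1/\ell)$. We conclude by \eqref{eq:expand}, since $\sum_x(\rho_x^\ell-m_N)=0$.
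\end{proof}

\subsection{The sector condition}

\begin{proof}[Proof of Lemma~\ref{lem:bounds}(a)]
A \emph{flow} on a set $I$ of sites is a family of functions $\Phi_{uv}$ of $(\eta_x)_{x\in I}$, indexed by the pairs $\{u,v\}\subset I$, with $\Phi_{uv}(\eta^{uv})=-\Phi_{uv}(\eta)$. Its divergence is $\sum\Phi_{uv}$. The bilinear form
\[
\Omega_\Phi(f,g):=\sum_{\{u,v\}}\av{\Phi_{uv}(\eta)f(\eta)g(\eta^{uv})}
\]
is antisymmetric. If the divergence is zero, this form vanishes whenever $f$ or $g$ is invariant under all permutations of $I$.

\medskip\noindent\textbf{Step 1.} We decompose $A$ into triangles. Let $\Phi^x$ be the flow whose only entry is $c_xs_x$, on the pair $\{x,x+1\}$. Its divergence is $h_x-h_{x+1}$, and
\[
\av{fAg}=N\sum_x\Omega_{\Phi^x}(f,g).
\]
Choose $r$ so that $c$ and $h$ depend only on $[-r,r]$, and set $I_x:=[x-r,x+r]$. By exchangeability, $h_x-h_y$ has mean zero under the uniform measure on each set of configurations in $I_x\cup I_y$ with a given number of particles. So it can be written as $\sum\nabla_{uv}\phi$, with the sum over pairs in $I_x\cup I_y$. The function $\phi$ is bounded uniformly, since at most $4r+2$ sites are involved. Thus $\Phi^{x,y}:=(\nabla_{uv}\phi)$ is a bounded flow with divergence $h_x-h_y$. The flow
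\[
\Theta^{x,y}:=\Phi^x+\Phi^{x+1,y}-\Phi^{x,y}
\]
has zero divergence, and $\sum_x\Theta^{x,y}=\sum_x\Phi^x$ for every $y$. Hence
\begin{equation}\label{eq:triangles}
\av{fAg}=\sum_{x,y}\Omega_{\Theta^{x,y}}(f,g).
\end{equation}

\medskip\noindent\textbf{Step 2.} We bound one triangle. Fix $x,y$, and write $\Omega:=\Omega_{\Theta^{x,y}}$, $I':=I_x\cup I_{x+1}$ and $I'':=I_y$. Let $\Pi$ average over the permutations of $I'\cup I''$. Let $\Pi'$ average over the group generated by the permutations of $I'$ and those of $I''$. We claim that
\[
\Omega(\Pi'f,\Pi'g)=0 .
\]
If $I'$ and $I''$ meet, then $\Pi'=\Pi$ and the claim is clear. Otherwise, fix the configuration outside $I'\cup I''$. Then $\Pi'f$ and $\Pi'g$ are functions of the number $j$ of particles in $I'$. A single exchange changes $j$ by at most one, so the flow projects to a flow of zero divergence on a finite path. Such a flow is zero, which proves the claim.

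It follows that
\[
\Omega(f,g)=\Omega(f-\Pi'f,\,g-\Pi g)+\Omega(\Pi'f-\Pi f,\,g-\Pi'g).
\]
Put $d_x(f):=\sum_{|z-x|\le r}\|\nabla_zf\|^2$. The groups have bounded order, and they are generated by the transpositions that appear in the following bounds:
\[
\|f-\Pi'f\|^2\le C\big(d_x(f)+d_y(f)\big),\qquad
\|f-\Pi f\|^2\le C\big(d_x(f)+d_y(f)+\|\nabla_{xy}f\|^2\big).
\]
Summed over $x$ and $y$, the first quantity is at most $C\cE(f)/N$. By \eqref{eq:move}, the second sums to at most $CN\cE(f)$. We have $|\Omega(f,g)|\le C\|f\|\|g\|$ for all $f,g$, and $\|\Pi'f-\Pi f\|\le\|f-\Pi f\|$. Cauchy--Schwarz in \eqref{eq:triangles} now gives the result.
\end{proof}

\section{Gaussian limit}\label{s:gauss}

This section proves Lemma~\ref{lem:limit}.

\begin{proof}[Proof of (a)]
By the central limit theorem recalled in the Appendix, $\av{G_N}\to\int G\,d\gamma$ for every polynomial $G$. Let $(G^i)$ be a linear basis of the polynomials that is orthonormal in $\cH$. For each $j$, the Gram matrix of $G^1_N,\dots,G^j_N$ tends to the identity. By the Gram--Schmidt process, there are orthonormal bases $(g_N^i)$ of $L^2(\nu)$ with $\|g^i_N-G^i_N\|\to0$ for each $i$. Define $J_Ng_N^i:=G^i$. Then $J_NG_N\to G$.

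For polynomials $G$ and $G'$, convergence in law and the moment bounds give
\[
\|\phi(Y)G_N-G'_N\|\to\|\phi G-G'\| .
\]
The second assertion follows by approximating $f$ by $G$, and then $\phi G$ by $G'$.
\end{proof}

\begin{proof}[Proof of (b)]
Assume that $\|f_N\|_1\le1$. Split $\T_N$ into $M$ intervals of nearly equal length, and let $\Pi^M$ average over the permutations inside each of them. Let $\Pi_j$ be the orthogonal projection on the polynomials of degree at most $j$ in $\eta$. These two projections commute. By \eqref{eq:poincare}, summed over the intervals, and by \eqref{eq:degree},
\[
\|f_N-\Pi^M\Pi_jf_N\|\le C\big(M^{-1}+j^{-1/2}\big).
\]
Let $\xi_i$ be the sum of $N^{-1/2}\be_x$ over the $i$-th interval. Then $\Pi^M\Pi_jf_N$ is a polynomial of degree at most $j$ in $\xi_1,\dots,\xi_{M-1}$, of norm at most one. This vector converges, with its moments, to a non-degenerate Gaussian vector. So the coefficients of the polynomial are bounded as $N\to\infty$.

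Approximate the indicators of the intervals in $L^2$ by trigonometric polynomials. By the same central limit theorem, each $\xi_i$ is then asymptotically as close as we wish, in every $L^p$ with $p<\infty$, to a finite combination of the $Y_n$. Hence, for each $\varepsilon>0$ and all large $N$, the vector $J_Nf_N$ lies within $\varepsilon$ of a fixed bounded subset of a finite dimensional space of polynomials. The sequence is therefore totally bounded.
\end{proof}

\begin{proof}[Proof of (c)]
Since $|\nabla_xY_n|\le C_nN^{-3/2}$, the norm $\|G_N\|_1$ is bounded for every polynomial $G$.

\medskip\noindent\textbf{Step 1.} We treat $L$ and $A$. Let $\varphi$ be local and let $n\ne0$ be fixed. Expanding $\varphi$ as in \eqref{eq:expand}, and using Lemma~\ref{lem:linear} and \eqref{eq:fourier}, we get
\begin{equation}\label{eq:BG}
\op{\textstyle N^{-1/2}\sum_xe_n(x)\varphi_x-\tilde\varphi'(m)Y_n}\to0,\qquad
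\op{\textstyle N^{-1}\sum_x\varphi_x-\tilde\varphi(m)}\to0 .
\end{equation}
With $\epsilon_n:=e^{-ik_n/N}-1$, we have $\nabla_xY_n=N^{-1/2}\epsilon_ne_n(x)s_x$. Therefore
\begin{gather*}
LY_n=-N^2|\epsilon_n|^2\,N^{-1/2}\sum_xe_n(x)h_x,\qquad
AY_n=N\epsilon_n\,N^{-1/2}\sum_xe_n(x)c_xs_x^2,\\
N^2\sum_xc_x\nabla_xY_n\nabla_xY_{n'}=N^2\epsilon_n\epsilon_{n'}\,N^{-1}\sum_xe_{n+n'}(x)c_xs_x^2 .
\end{gather*}
By \eqref{eq:BG}, up to errors that vanish in $\op{\cdot}$, these three quantities equal $-Dk_n^2Y_n$, $-2i\sigma'k_nY_n$ and $2\sigma k_n^2\mathbf 1_{n'=-n}$.

Now apply Taylor's formula to $G$, to second order for $L$ and to first order for $A$. The remainders are $O(1/N)$ in $L^2(\nu)$. We obtain
\[
\|LG_N-(L_\infty G)_N\|_{-1}+\|AG_N-(A_\infty G)_N\|_{-1}\to0,
\]
where
\[
L_\infty:=\sum_{n\ne0}k_n^2\big(\sigma\partial_n\partial_{-n}-Dy_n\partial_n\big),\qquad
A_\infty:=-2i\sigma'\sum_{n\ne0}k_ny_n\partial_n .
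\]
In particular, $\cE(G_N)\to\cE_\infty(G)$, and
\[
|(L_\infty G,f)|=\lim|\av{\overline{LG_N}f_N}|\le C\,\cE_\infty(G)^{1/2}.
\]
Expanding $f$ in Hermite polynomials, we deduce that $f\in\cH^1$. Moreover,
\[
\av{\bar G_N(L+a_NA)f_N}\to\big((L_\infty-aA_\infty)G,f\big),
\]
and this limit is the first sum in $\ft(G,f)$.

\medskip\noindent\textbf{Step 2.} We treat $W$. With $\varphi=\frac12c_0s_0^2$,
\[
W=\sum_{|S|\ge2}\hat\varphi(S)\Big(\sum_x\be_{S+x}-\sum_x\av{\be_{S+x}}\Big),\qquad
\sum_{|S|=2}\hat\varphi(S)\to\frac{\sigma''}2 .
\]
Fix $M$. Using \eqref{eq:fourier} with $w\equiv1$, replace each sum, and its mean, by the corresponding Fourier series. The error is at most $CM^{-1/2}$. The terms of these series are dominated by $C\min(1,M^2/n^2)$, so we may let $N\to\infty$ term by term.

If $|S|\ge3$, the second bound in \eqref{eq:fourier} gives $\op{X_{-n}}\le CN^{-1/2}$. Hence $\av{\bar G_NY_nX_{-n}f_N}$ and $\av{Y_nX_{-n}}$ tend to $0$. If $|S|=2$, then $Y_nX_{-n}=|Y_n|^2$. Writing $\kappa_n:=\lim_Nq_n^2$, we obtain
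\[
\limsup_{N\to\infty}\Big|\av{\bar G_NWf_N}-\frac{\sigma''}2\sum_{n\ne0}\kappa_n\big(G,(|y_n|^2-\chi)f\big)\Big|\le C_GM^{-1/2}.
\]
We have $|\kappa_n|\le1$, and $\kappa_n\to1$ as $M\to\infty$. By \eqref{eq:tail} and dominated convergence, $b_N\av{\bar G_NWf_N}$ converges to the second sum in $\ft(G,f)$.
\end{proof}

\appendix
\section{Classical facts}

\paragraph{Moving a particle.} The exchange of $u$ and $v$ is a product of nearest neighbor exchanges that uses each bond between them at most twice. As $c$ is bounded below,
\begin{equation}\label{eq:move}
\|\nabla_{uv}f\|\le2\sum_{u\le x<v}\|\nabla_xf\|,\qquad
\frac1N\sum_{u,v}\|\nabla_{uv}f\|^2\le C\,\cE(f).
\end{equation}

\paragraph{The Bernoulli--Laplace spectrum.} On the configurations of $l$ sites with $K$ particles, the operator $-l^{-1}\sum_{u<v}\nabla_{uv}$ has the eigenvalues $j(l-j+1)/l$, for $0\le j\le\min(K,l-K)$. The eigenspaces of index at most $j$ span the polynomials of degree at most $j$ \cite{DS,Fil}. Since $j(l-j+1)/l\ge j/2$, \eqref{eq:move} gives
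\begin{equation}\label{eq:degree}
\|f-\Pi_jf\|^2\le\frac{C}{j+1}\,\cE(f).
\end{equation}
The case $j=0$, on the ring and in an interval $I$, gives the Poincar\'e inequalities of \cite{Qua}:
\begin{equation}\label{eq:poincare}
\|f-\av f\|^2\le C\,\cE(f),\qquad
\|f-\Pi_If\|^2\le C|I|^2\sum_{x,\,x+1\in I}\|\nabla_xf\|^2 ,
\end{equation}
where $\Pi_I$ averages over the permutations of $I$.

\paragraph{The central limit theorem.} Let $\phi$ be a real, bounded, piecewise continuous function on the circle. Under $\nu$, the variable $N^{-1/2}\sum_x\phi(x/N)\be_x$ converges, with all its moments, to a centered Gaussian variable of variance $\chi\big(\int\phi^2-(\int\phi)^2\big)$ \cite{WW}. By linearity, the convergence is joint for finitely many $\phi$.

\begin{thebibliography}{99}
\bibitem{ADLW} C. Appert-Rolland, B. Derrida, V. Lecomte and F. van Wijland. Universal cumulants of the current in diffusive systems on a ring. \emph{Phys. Rev. E} 78, 021122, 2008.
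\bibitem{BDGJL} L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio and C. Landim. Non equilibrium current fluctuations in stochastic lattice gases. \emph{J. Stat. Phys.} 123, 2006.
\bibitem{MFT} L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio and C. Landim. Macroscopic fluctuation theory. \emph{Rev. Mod. Phys.} 87, 2015.
\bibitem{BGL} L. Bertini, D. Gabrielli and C. Landim. Concurrent Donsker--Varadhan and hydrodynamical large deviations. arXiv:2111.05892.
\bibitem{BD} T. Bodineau and B. Derrida. Distribution of current in nonequilibrium diffusive systems and phase transitions. \emph{Phys. Rev. E} 72, 066110, 2005.
\bibitem{BDLW} T. Bodineau, B. Derrida, V. Lecomte and F. van Wijland. Long range correlations and phase transitions in non-equilibrium diffusive systems. \emph{J. Stat. Phys.} 133, 2008.
\bibitem{CCS} R. Carmona, Q. Cormier and H. M. Soner. Kuramoto mean field game with intrinsic frequencies. arXiv preprint, September 2025.
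\bibitem{Dag} B. Dagallier. Fluctuations and correlations in weakly asymmetric simple exclusion on a ring subject to an atypical current. arXiv:2310.16793.
\bibitem{DS} P. Diaconis and M. Shahshahani. Time to reach stationarity in the Bernoulli--Laplace diffusion model. \emph{SIAM J. Math. Anal.} 18, 1987.
\bibitem{Fil} Y. Filmus. An orthogonal basis for functions over a slice of the Boolean hypercube. \emph{Electron. J. Combin.} 23, 2016.
\bibitem{GJ} P. Gon\c calves and M. Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. \emph{Arch. Ration. Mech. Anal.} 212, 2014.
\bibitem{JM} M. Jara and O. Menezes. Non-equilibrium fluctuations of interacting particle systems. arXiv:1810.09526.
\bibitem{Kato} T. Kato. \emph{Perturbation Theory for Linear Operators}. Springer, second edition, 1976.
\bibitem{KL} C. Kipnis and C. Landim. \emph{Scaling Limits of Interacting Particle Systems}. Springer, 1999.
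\bibitem{KS} K. Kuwae and T. Shioya. Convergence of spectral structures: a functional analytic theory and its applications to spectral geometry. \emph{Comm. Anal. Geom.} 11, 2003.
\bibitem{PM} S. Prolhac and K. Mallick. Cumulants of the current in the weakly asymmetric exclusion process. arXiv:0902.0570.
\bibitem{Qua} J. Quastel. Diffusion of color in the simple exclusion process. \emph{Comm. Pure Appl. Math.} 45, 1992.
\bibitem{Sei} R. Seiringer. The excitation spectrum for weakly interacting bosons. \emph{Comm. Math. Phys.} 306, 2011.
\bibitem{Simon} D. Simon. Bethe ansatz for the weakly asymmetric simple exclusion process and phase transition in the current distribution. arXiv:1011.3590.
\bibitem{Var} S. R. S. Varadhan. Self diffusion of a tagged particle in equilibrium for asymmetric mean zero random walk with simple exclusion. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 31, 1995.
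\bibitem{WW} A. Wald and J. Wolfowitz. Statistical tests based on permutations of the observations. \emph{Ann. Math. Statist.} 15, 1944.
\end{thebibliography}

\end{document}
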